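\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\LL{\mathcal L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Quadratic Waring's problem and the discriminant of a totally real order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\O$ be a totally real order of degree $d$ and discriminant $\Delta$. We prove that every sum of squares of $r$-ary linear forms over $\O$ is a sum of $O\bigl(r^2(d\log(2rd)+\log\Delta)\bigr)$ such squares, and that the same holds for quadratic lattices. The bound of Kr\'asensk\'y and Yatsyna is exponential in $\sqrt{rd}$, and no estimate over $\Z$ can give the new bound through their inequality $g_\O(r)\le g_\Z(rd)$. We also prove matching lower bounds: for all $r$, $d$ and $X$, the largest $g$-invariant in degree at most $d$ and discriminant at most $X$ is $r^2\min\{d^2,\log X\}$, up to powers of $\log(2rd)$.
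\end{abstract}

\maketitle

\section{Introduction}

The \emph{quadratic Waring's problem} over a ring $R$ asks for the least number $g_R(r)$ such that every sum of squares of linear forms in $r$ variables over $R$ is a sum of $g_R(r)$ such squares. Mordell and Ko \cite{Mo,Ko} found $g_\Z(r)=r+3$ for $r\le5$, and Kim and Oh \cite{KO} found $g_\Z(6)=10$. For large $r$, Beli, Chan, Icaza and Liu \cite{BCIL} proved $g_\Z(r)=O(\mathrm e^{(4+2\sqrt2+\varepsilon)\sqrt r})$.

For rings of integers of totally real fields, the $g$-invariants are finite by work of Icaza \cite{Ic}, although even the \emph{Pythagoras number} $g_R(1)$ is unbounded as the field varies \cite{Sch}. Chan and Icaza \cite{CI} gave a bound exponential in $\sqrt r$ when the class number is one. Extending the case $r=1$ of Kala and Yatsyna \cite{KY}, Kr\'asensk\'y and Yatsyna \cite[Thm.~1.1]{KrY} showed that every order $\O$ of degree $d$ satisfies
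\begin{equation}\label{eq:KrY}
g_\O(r)\le g_\Z(rd)=O\bigl(\mathrm e^{(4+2\sqrt2+\varepsilon)\sqrt{rd}}\bigr).
\end{equation}
For small $r$ and $d$, the first inequality is often an equality \cite{Pe,Ti,KRS,KrY}.

The $r$-ary quadratic forms over a field of degree $d$ make up a $\Q$-space of dimension about $r^2d/2$. The passage to $\Z$ in \eqref{eq:KrY} raises this to about $r^2d^2/2$. We show that the smaller dimension controls the problem unless the discriminant is very large. Below, $G_\O(r)$ is the lattice version of the invariant from \cite{KrY}, all implied constants are absolute, and
\[
\LL=\log(2rd).
\]

\begin{theorem}\label{th:main}
Let $\O$ be an order of discriminant $\Delta$ in a totally real number field of degree $d$. Then, for every $r\ge1$,
\[
g_\O(r)\le G_\O(r)\ll r^2(d\LL+\log\Delta).
\]
\end{theorem}

There is no condition on the class number, and $\O$ need not be maximal. More generally, the discriminant of any subring may be used.

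\begin{theorem}\label{th:relative}
Let $K\supset F$ be totally real number fields with $[K:\Q]=d$. Let $\O$ be an order in $K$ containing an order of $F$ of discriminant $\Delta_0$. Then
\[
G_\O(r)\ll r^2[K:F]^2\bigl([F:\Q]\LL+\log\Delta_0\bigr).
\]
\end{theorem}

The choice $F=K$ is Theorem \ref{th:main}, and $F=\Q$ gives $G_\O(r)\ll r^2d^2\LL$. Up to logarithms, the smaller of these two bounds is optimal in the whole range of the parameters.

\begin{theorem}\label{th:sharp}
For $r,d\ge1$ and $X\ge2$, let $g^*(r,d,X)$ be the maximum of $g_\O(r)$ over all totally real orders of degree at most $d$ and discriminant at most $X$. Then
\[
\LL^{-5}\ll\frac{g^*(r,d,X)}{r^2\min\{d^2,\log X\}}\ll\LL .
\]
The same holds with $G_\O$ in place of $g_\O$.
\end{theorem}

The orders behind the lower bound include a classical family.

\begin{corollary}\label{co:cyclotomic}
Let $p$ be an odd prime, $K=\Q(\zeta_p+\zeta_p^{-1})$ and $d=(p-1)/2$. Then, for every $r\ge1$,
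\[
r^2d\LL^{-4}\ll g_{\O_K}(r)\le G_{\O_K}(r)\ll r^2d\LL,
\qquad\text{whereas}\qquad g_\Z(rd)\gg r^2d^2\LL^{-4}.
\]
In particular, the Pythagoras number of $\O_K$ is $p^{1+o(1)}$.
\end{corollary}

So for these fields the first inequality in \eqref{eq:KrY} loses a factor $\gg d\LL^{-5}$, and Theorem \ref{th:main} cannot be reached by improving the estimates for $g_\Z$.

We do not determine the correct powers of $\LL$. Also, Theorem \ref{th:sharp} describes the worst case rather than each order, and apart from the cyclotomic ones, the orders in its proof need not be maximal.

The upper bounds are proved in Section \ref{se:proof}. We merge pairs of squares by a pigeonhole argument of the kind used by Eisenbrand and Shmonin \cite{ES} for integer cones. Such an argument needs bounded coefficients, so we apply it in a suitable quotient. The resulting error is absorbed by a form which is large in every direction. The principle that large forms need few squares goes back to \cite{HKK} and underlies \cite{Ic,BCIL,CI}; Section \ref{se:fine} contains a version with a polynomial threshold. The lower bounds are proved by counting in Section \ref{se:lower}.

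\section{Preliminaries}

\subsection{Quadratic forms, lattices, $g$-invariants}\label{ss:forms}
Let $\O$ be an order in a totally real field $K$ of degree $d$. A \emph{quadratic lattice} of rank $r$ is a finitely generated $\O$-module $L$ spanning an $r$-dimensional quadratic space $(KL,Q)$. Put $V=\operatorname{Hom}_K(KL,K)$ and $P=\operatorname{Hom}_\O(L,\O)\subset V$. Then $Q$ is an element of the symmetric square $\Sym^2V$, taken over $K$. The lattice is \emph{represented by a sum of $N$ squares} if $Q=v_1^2+\dots+v_N^2$ with $v_i\in P$.

The invariant $G_\O(r)$ is the least $N$ that suffices for all lattices of rank $r$ which are represented by some sum of squares. Restricting to free lattices gives $g_\O(r)$, so $g_\O(r)\le G_\O(r)$.

For additive subgroups $M,M'\subset V$, we write $MM'$ for the subgroup of $\Sym^2V$ generated by the products of their elements, and $M^2=MM$.

\subsection{Euclidean lattices}
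For a $\Z$-lattice $\Omega$ of rank $k$ in a Euclidean space, $\lambda_1(\Omega)\le\dots\le\lambda_k(\Omega)$ are the successive minima. We put $\lambda(\Omega)=\lambda_k(\Omega)$ and $\lambda(0)=0$. By rounding coordinates, every point of $\R\Omega$ is within $k\lambda(\Omega)$ of $\Omega$. Minkowski's second theorem and Banaszczyk's transference theorem \cite{Ba} give
\begin{equation}\label{eq:transference}
\prod_i\lambda_i(\Omega)\le k^{k/2}\operatorname{covol}\Omega,
\qquad
\lambda(\Omega)\,\lambda_1(\Omega^*)\le k,
\end{equation}
where $\Omega^*$ is the dual lattice.

\subsection{Number fields, orders}
Let $\sigma$ run through the embeddings of $K$. For $\alpha\in K$ put $|\alpha|=\max_\sigma|\sigma\alpha|$. For $x\in K^N$ put $\|x\|^2=\Tr(x\cdot x)$; this is the standard norm on $K^N\otimes\R=\bigoplus_\sigma\R^N$. Nonzero algebraic integers satisfy $|\alpha|\ge1$. Hence a coset of $\O_K$ contains at most $(2Y+1)^d$ elements with $|\alpha|\le Y$.

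We write $\O^\vee$ for the dual of $\O$ under the trace form. The next lemma deals with the conductor and the different at once.

\begin{lemma}\label{le:f}
If $\O$ has discriminant $\Delta$, there is a nonzero $f\in\O$ with
\[
f\O_K\subset\O,\qquad f\O_K^\vee\subset\O_K,\qquad |f|\le\Delta^{3/(2d)}.
\]
Moreover, $\lambda(\O_K)\le d|f|$.
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_d$ be a basis of $\O^\vee$, and put $\mathfrak b=\O_K\O^\vee$. Write multiplication by $\sum X_i\beta_i$ as a matrix, using a basis of $\O$ in the source and of $\O^\vee$ in the target. Its entries lie in $\Z[X_1,\dots,X_d]$, and its determinant is $\pm\Delta\,\mathrm N(\sum X_i\beta_i)$. By Gauss's lemma, this norm form has content $\mathrm N\mathfrak b$. Hence $\mathrm N\mathfrak b\ge1/\Delta$, and $\mathfrak b^{-1}$ has covolume at most $\Delta^{3/2}$.

Minkowski's theorem gives a nonzero $f\in\mathfrak b^{-1}$ of the required size. We have $f\O_K\O^\vee\subset\O_K$. Taking traces gives the first inclusion, and $\O_K^\vee\subset\O^\vee$ gives the second. The second inclusion implies $\lambda_1(\O_K^\vee)\ge1/|f|$, so the last claim follows from \eqref{eq:transference}.
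\end{proof}

\section{An observation about fine lattices}\label{se:fine}

Let $\Omega$ be a full lattice in a Euclidean space $E$ of dimension $k$. Denote by $S(\Omega)$ the group of symmetric tensors in $\Omega\otimes_\Z\Omega$. It is generated by the tensors $x\otimes x$ with $x\in\Omega$. We regard symmetric tensors as self-adjoint operators on $E$.

\begin{proposition}\label{pr:fine}
Suppose that $\lambda(\Omega)\le(20k)^{-3}$, and let $A\in S(\Omega)$ have all eigenvalues in $[\frac34,\frac54]$. Then $A$ is a sum of at most $9k$ tensors $x\otimes x$ with $x\in\Omega$.
\end{proposition}

\begin{proof}
Choose independent vectors attaining the minima $\lambda_i=\lambda_i(\Omega)$. Let $E_i$ be the span of the first $i$ of them, and put $\Omega_i=\Omega\cap E_i$. Take $\xi_i\in E_i$ orthogonal to $E_{i-1}$ with $\langle\xi_i,\Omega_i\rangle=\Z$. Then $\prod\|\xi_i\|=1/\operatorname{covol}\Omega$. So the numbers $\kappa_i=\lambda_i\|\xi_i\|\ge1$ satisfy $\prod\kappa_i\le k^{k/2}$.

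We remove one dimension at a time, starting with $A_k=A$. Suppose that $A_i\in S(\Omega_i)$ has its eigenvalues on $E_i$ in $[\frac12,\frac54]$. Put
\[
c=\langle A_i\xi_i,\xi_i\rangle,\qquad w=A_i\xi_i/c,\qquad B=\lceil\lambda_i^{-1/2}\rceil,\qquad \mu=k\lambda_i .
\]
Then $c$ is a positive integer, $cw\in\Omega_i$ and $\langle\xi_i,w\rangle=1$. Let $h=h_i\ge0$ be maximal with $1+B^2+\dots+B^{2h}\le c$. By Lagrange's theorem, $c=\sum_{j=0}^{h+4}m_j^2$, where $m_j=B^j$ for $j\le h$ and $0\le m_j<B^{h+1}$ for $j>h$.

For $m\in\Z$, every point of $mw+E_{i-1}$ is within $\mu$ of a point of $\Omega_i$ in the same hyperplane. We choose $u_j=m_jw+e_j\in\Omega_i$ with $e_j\in E_{i-1}$ in decreasing order of $j$, writing $s_j=\sum_{l\ge j}m_le_l$.
\begin{itemize}
\item For $j>h$, take $\|e_j\|\le\mu$. Then $\|s_{h+1}\|\le4B^{h+1}\mu$.
\item For $1\le j\le h$, take $e_j$ within $\mu$ of $-s_{j+1}/B^j$. Then $\|s_j\|\le B^j\mu$.
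\item Take $u_0=cw-\sum_{j\ge1}m_ju_j$. Then $e_0=-s_1$, so $s_0=0$.
\end{itemize}
In each case $\|e_j\|\le5B\mu$, and so $\|e_j\|^2\le100k^2\lambda_i$. As $s_0=0$, we have
\[
A_{i-1}:=A_i-\sum_ju_j\otimes u_j=(A_i-c\,w\otimes w)-\sum_je_j\otimes e_j .
\]
This operator kills $\xi_i$, so it lies in $S(\Omega_{i-1})$. Its eigenvalues are at most $\frac54$. The value of the quadratic form $A_i-c\,w\otimes w$ at $y\in E_{i-1}$ is $\min_t\langle A_i(y+t\xi_i),y+t\xi_i\rangle$. Hence the least eigenvalue drops by at most $\sum_j\|e_j\|^2$.

Next, $\lambda_i^{-h_i}\le c\le2\kappa_i^2\lambda_i^{-2}$ gives $h_i\le3+2\log\kappa_i/\log(1/\lambda_i)$. These upper bounds add up to at most $4k$. So at every stage we have used at most $9k$ vectors in total, and the least eigenvalue has dropped by at most $900k^3\lambda_k<\frac14$. The construction therefore continues down to $A_0=0$.
\end{proof}

\section{The main proof}\label{se:proof}

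Both upper bounds follow from one statement, which involves no hypothesis on the module generated by the linear forms.

\begin{theorem}\label{th:general}
There is an absolute constant $C$ with the following property. Let $\O$ be an order of discriminant $\Delta$ in a totally real field $K$ of degree $d$, and let $v_1,\dots,v_N$ lie in an $r$-dimensional $K$-space $V$. If $N\ge Cr^2(d\LL+\log\Delta)$, then $Q=\sum v_i^2\in\Sym^2V$ is a sum of fewer than $N$ squares of elements of $P=\sum\O v_i$.
\end{theorem}

\begin{proof}
Put $H=2rd\Delta^{1/d}$. It is enough to shorten a part of the sum, so assume $N=\lceil Cr^2d\log H\rceil$. Put $T=100NH^2$. Then $T\le200CH^5$, and hence
\begin{equation}\label{eq:large}
\frac{N}{r^2d\log T}\ge\frac{C}{5+\log_2(200C)} .
\end{equation}
The implied constants below do not depend on $C$, and we take $C$ so large that this ratio dominates them. With $f$ from Lemma \ref{le:f}, we have
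\[
100Nrd\le T,\qquad |f|\le T,\qquad\lambda(\O_K)\le T^2 .
\]
Let $\pi:K^N\to V$ send the standard basis to $v_1,\dots,v_N$.

\smallskip
\emph{Step 1: splitting the space.}
For a $K$-subspace $U\subset K^N$, let $p_U$ be the orthogonal projection onto $U$; it is $K$-linear. Start with $U=K^N$. Replace $U$ by $U\cap z^\perp$ as long as there is a $z\in\O_K^N$ such that either
\begin{enumerate}
\item[(i)] $0<\|p_Uz\|\le T^{-1}$, or
\item[(ii)] $0<\|p_Uz\|\le T^{10}$ and $z$ is orthogonal to $U\cap\ker\pi$.
\end{enumerate}
Let $z_1,\dots,z_s$ be the vectors used. Their projections $z_1^*,\dots,z_s^*$ form their Gram--Schmidt orthogonalisation over $K$. The Gram determinant $\prod_a(z_a^*\cdot z_a^*)$ is a nonzero algebraic integer, so $\prod_a\|z_a^*\|\ge1$. A move of type (ii) lowers $\dim\pi(U)$, so there are at most $r$ such moves. There are therefore at most $10r$ other moves, and $s\le11r$.

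From now on $U$ is the final subspace. Put $\Lambda=U\cap\O_K^N$, $V_0=\pi(U)$ and $M_0=\pi(\Lambda)$. Give $E=V_0\otimes\R$ the quotient norm from $U\otimes\R$. It satisfies $\|\alpha v\|\le|\alpha|\,\|v\|$ for $\alpha\in K$.

The dual of $\Lambda$ is $p_U((\O_K^\vee)^N)$, so $f\Lambda^*\subset p_U(\O_K^N)$. The dual of $M_0$ is isometric to the set of vectors of $\Lambda^*$ orthogonal to $U\cap\ker\pi$. Since no further move is possible, $\lambda_1(\Lambda^*)\ge T^{-2}$ and $\lambda_1(M_0^*)\ge T^9$. By \eqref{eq:transference},
\begin{equation}\label{eq:minima}
\lambda(\Lambda)\le T^3,\qquad\lambda(M_0)\le T^{-8}.
\end{equation}

A shorter representation in $K^N/(U\cap\ker\pi)$ maps to one in $V$. We replace $V$ by this quotient, and change $\pi$, $v_i$, $P$ and $Q$ accordingly. This does not affect $V_0$ or $M_0$. Now $\ker\pi\subset U$, and
\[
V=V_0\oplus V_1,\qquad V_1=\pi(U^\perp),\qquad\dim V_0\le r,\qquad\dim V_1=s .
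\]
Write $v=v'+v''$ with $v'\in V_0$ and $v''\in V_1$. Put $M=\pi(\O_K^N)$. Then $M_0=M\cap V_0$ and $fM\subset P$.

The sum $\sum\pi(\epsilon)^2$ over an orthonormal basis $(\epsilon)$ of $\bigoplus_\sigma\R^N$ does not depend on the basis. For the standard basis it equals $Q$, because products of vectors belonging to different $\sigma$ vanish. Taking a basis adapted to $\ker\pi\subset U$ instead, we find
\begin{equation}\label{eq:split}
Q=Q_0+Q_1,\qquad Q_j\in\Sym^2V_j,\qquad Q_0=\sum\eta^2,
\end{equation}
where $\eta$ runs through an orthonormal basis of $E$.

\smallskip
\emph{Step 2: merging squares.}
For $x\in\{0,1\}^N$, the vector $\sum x_iv_i''$ is determined by the algebraic integers $z_a\cdot x$. Once those with smaller index are known, $z_a^*\cdot x$ lies in a known coset of $\O_K$ and determines $z_a\cdot x$. As $|z_a^*\cdot x|\le T^{11}$, there are only $T^{O(rd)}$ such vectors.

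Let $W$ be a maximal set of indices for which the subset sums of the $v_w''$, $w\in W$, are distinct. Then $\#W\ll rd\log T$. By maximality, each $v_i''$ is a combination of the $v_w''$ with coefficients in $\{0,\pm1\}$. These coefficients define a $K$-linear projection $\rho$ of $K^N$ onto $K^W$, of operator norm at most $N$, with $\rho x-x\in U$ for all $x$. In particular,
\begin{equation}\label{eq:generate}
M=M_0+\sum_{w\in W}\O_Kv_w .
\end{equation}

Group the indices outside $W$ into disjoint pairs, leaving out at most one index. For a set $J$ of these pairs put
\[
F_J=\sum_{\{i,j\}\in J}v_iv_j,\qquad B_J(x,y)=\sum_{\{i,j\}\in J}(x_iy_j+x_jy_i).
\]
The component of $F_J$ in $\Sym^2V_1$ is determined by the algebraic integers $B_J(z_a,z_b)$. Since the pairs are disjoint, $|B_J(z_a^*,z_b^*)|\le T^{20}$. Arguing as above, in the lexicographic order of $(a,b)$, we see that this component takes $T^{O(r^2d)}$ values. The group $M^2/f^2M^2$ also has order $T^{O(r^2d)}$, because $M^2$ is an $\O_K$-lattice of rank $O(r^2)$.

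Thus, among any sufficiently large multiple of $r^2d\log T$ pairs, two different subsets $J$ give the same component and the same class. Subtracting, we get a nonempty signed sum of products $v_iv_j$ which lies in $f^2M^2$ and has zero component in $\Sym^2V_1$. Remove the pairs used and repeat. By \eqref{eq:large}, we end with a signed sum
\[
F=\sum\varepsilon_{ij}v_iv_j,\qquad\varepsilon_{ij}=\pm1,
\]
over at least $N/4$ disjoint pairs, which has the same two properties.

The $\O_K$-module $M/M_0$ is torsion-free, hence projective. So $M=M_0\oplus M_1$ for some $M_1$, and $M^2=M_0M\oplus M_1^2$. The projection to $\Sym^2V_1$ kills the first summand and is injective on the second. Hence $F\in f^2M_0M$, and \eqref{eq:generate} gives
\[
F=\sum_{w\in W}v_wx_w+F_0,\qquad x_w\in fM_0,\quad F_0\in(fM_0)^2 .
\]

Let $\Sigma$ be the additive group generated by the squares of elements of $fM_0$. It contains $2(fM_0)^2$. Replace each pair occurring in $F$ by the single vector $v_i+\varepsilon_{ij}v_j$, replace each $v_w$ by $v_w-x_w$, and keep the other $v_i$. This gives $u_1,\dots,u_{N_1}\in P$ with $N_1\le3N/4$ and
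\begin{equation}\label{eq:congruence}
\sum_tu_t^2=Q+2F_0+\sum_wx_w^2\equiv Q\pmod\Sigma .
\end{equation}
We still regard $W$ as a subset of the new index set, with $u_w''=v_w''$.

\smallskip
\emph{Step 3: making the components in $V_0$ small.}
Let
\[
\Lambda_1=\Bigl\{c\in\O_K^{N_1}:\sum_tc_tu_t''=0\Bigr\}.
\]
The elements of $\Lambda_1$ supported on $W$ form the lattice $\Lambda\cap K^W=\rho(\Lambda)$, whose last minimum is at most $NT^3$. For $t\notin W$, the vector $u_t''$ is a combination of the $u_w''$ with coefficients in $\{0,\pm1,\pm2\}$. Multiply these relations by $d$ independent elements of $\O_K$ of length at most $T^2$. Together with $\rho(\Lambda)$, the results span $\Q\Lambda_1$. Hence $\lambda(\Lambda_1)\le T^4$.

Let $\Xi\subset V_0^{N_1}$ be the group generated by the tuples $(f^2c_tx)_t$ with $c\in\Lambda_1$ and $x\in M_0$. It is a lattice of rank at most $Nrd\le T$, and
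\[
\lambda(\Xi)\le|f|^2\lambda(\Lambda_1)\lambda(M_0)\le T^{-2}.
\]
Comparing the mixed components in \eqref{eq:split} and \eqref{eq:congruence} gives $\sum_tu_t''\otimes u_t'=0$ in $V_1\otimes_KV_0$. This says that $(u_t')_t\in\Q\Xi$. So there is a tuple $(y_t)_t\in\Xi$ with
\[
\sum_t\|u_t'-y_t\|^2\le T^{-2}.
\]

Each $y_t$ lies in $fM_0\subset P$. Moreover, $\sum_tu_ty_t$ is a sum of terms $(f\sum_tc_tu_t)(fx)$ with $\sum_tc_tu_t\in M\cap V_0=M_0$. Thus \eqref{eq:congruence} remains true when $u_t$ is replaced by $u_t-y_t$. The remainder lies in $\Sigma$, so it equals its component in $\Sym^2V_0$:
\[
R:=Q-\sum_t(u_t-y_t)^2=Q_0-\sum_t(u_t'-y_t)^2\in\Sigma .
\]

\smallskip
\emph{Step 4: the remainder.}
If $V_0=0$, we are done. Otherwise put $\Omega=fM_0$ and $k=\dim E\le rd$. By \eqref{eq:minima}, $\lambda(\Omega)\le T^{-7}\le(20k)^{-3}$.

Let $\Phi$ be the linear map from symmetric tensors in $E\otimes_\R E$ to $(\Sym^2V_0)\otimes\R$ given by $\Phi(x\otimes x)=x^2$. Since $R\in\Sigma$, the fibre $\Phi^{-1}(R)$ meets $S(\Omega)$. By \eqref{eq:split}, it also contains
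\[
I-\sum_t(u_t'-y_t)\otimes(u_t'-y_t),
\]
which is within $T^{-2}$ of the identity $I$ in operator norm.

Write $x\odot y=x\otimes y+y\otimes x$. The kernel of $\Phi$ is spanned by the tensors $(\omega x)\odot y-x\odot(\omega y)$. By trilinearity, it suffices to take $\omega\in\O_K$ with $|\omega|\le T^2$ and $x,y\in\Omega$ of length at most $T^{-7}$. These tensors lie in $S(\Omega)$ and have norm at most $4T^{-12}$. The kernel has dimension at most $T^2$, so rounding coordinates gives $A\in S(\Omega)$ with
\[
\Phi(A)=R,\qquad\|A-I\|\le T^{-2}+4T^{-10}\le\tfrac14 .
\]
By Proposition \ref{pr:fine}, $R$ is a sum of at most $9rd$ squares of elements of $\Omega\subset P$. Hence $Q$ is a sum of at most $3N/4+9rd<N$ squares of elements of $P$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:relative}]
Take a shortest representation $Q=\sum v_i^2$ of a lattice of rank $r$, as in Subsection \ref{ss:forms}. Following \cite{KY,KrY}, regard $V$ as an $F$-space of dimension $r[K:F]$. An identity in its symmetric square over $F$ implies the same identity over $K$. So Theorem \ref{th:general}, applied to the given order of $F$, bounds the number of terms. The value of $\LL$ is unchanged, since $r[K:F][F:\Q]=rd$.
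\end{proof}

\section{Orders with large $g$-invariants}\label{se:lower}

Fix $r,k\ge1$ and an odd prime $p=2m+1$. Put $n=rmk$ and $T=(10n)^3$. Let $\zeta=\zeta_p$, and define
\[
\omega_a=\zeta^a+\zeta^{-a},\qquad s_a=\frac{\zeta^a-\zeta^{-a}}{\zeta-\zeta^{-1}},\qquad\nu_b(x)=\prod_{i=1}^b(x-Ti).
\]
The polynomial $\nu_k(x)-2$ is Eisenstein at the primes of $\Q(\omega_1)$ above $2$. For a root $\theta$, the ring
\[
\O=\Z[\omega_1,\theta]
\]
is therefore an order of degree $mk$. For $k=1$ it is the ring of integers of $\Q(\omega_1)$. For $k\ge2$, a change of sign gives a root $\theta_j\in(Tj-1,Tj+1)$ for each $j=1,\dots,k$. Thus $\O$ is totally real. Since $\Z[\omega_1]$ has discriminant $p^{m-1}$, the discriminant $\Delta$ of $\O$ satisfies
\begin{equation}\label{eq:disc}
\log\Delta\le mk\log p+mk^2\log(kT)\ll mk^2\log(2n).
\end{equation}

\begin{proposition}\label{pr:lower}
This order satisfies $g_\O(r)\gg r^2mk^2/\log^4(2n)$.
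\end{proposition}

We shall construct more forms than can be written with fewer squares. Since $g_\O(r)\ge1$, we may assume that $n$ is large.

\subsection{What a sum of squares determines}
Each $s_a$ is a monic integer polynomial of degree $a-1$ in $\omega_1$. So the linear forms
\[
[i,a,b]=s_a\nu_b(\theta)X_i,\qquad1\le i\le r,\quad1\le a\le m,\quad0\le b<k,
\]
are a $\Z$-basis of the linear forms over $\O$. Let $|u|_2$ be the Euclidean norm of the coordinates of $u$ in this basis. The next lemma uses the realisation of $\Z^m$ as a twisted trace form from \cite{BOV}.

\begin{lemma}\label{le:norm}
If $\sum u_j^2=\sum v_t^2$ and $\sum|v_t|_2^2\le R$ for an integer $R\le n^2$, then $\sum|u_j|_2^2\le R$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:product}
(\zeta-\zeta^{-1})^2s_as_{a'}=\omega_{a+a'}-\omega_{a-a'} .
\end{equation}
With $\gamma=-(\zeta-\zeta^{-1})^2/p$, it follows that the $s_a$ are orthonormal for the form $\Tr(\gamma xy)$ on $\Q(\omega_1)$.

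Consider the matrix with entries $\nu_b(\theta_j)/\nu_{j-1}(\theta_j)$. The entries with $b=j-1$ equal $1$, and all others have absolute value at most $3/T$. This is immediate for $b<j-1$. For $b\ge j$, use $\nu_b(\theta_j)=2/\prod_{i>b}(\theta_j-Ti)$ and $|\nu_{j-1}(\theta_j)|\ge1$. So the matrix is within $\varepsilon=3k/T$ of the identity in operator norm.

The embeddings of $\O$ are the pairs consisting of an embedding $\sigma$ of $\Q(\omega_1)$ and a root $\theta_j$. Let $\tau(Q)$ be the sum of the images of all diagonal coefficients of $Q$ under all embeddings, with weights $\sigma(\gamma)/\nu_{j-1}(\theta_j)^2$. Then $\tau$ is additive, and
\[
(1-\varepsilon)^2|u|_2^2\le\tau(u^2)\le(1+\varepsilon)^2|u|_2^2 .
\]
Hence the integer $\sum|u_j|_2^2$ is at most $(1+5\varepsilon)R<R+1$.
\end{proof}

Let $J$ be the set of integers in $(m/4,m/2)$ if $m\ge100$, and let $J=\{1\}$ otherwise. Let $\mathcal S$ be the set of all $[i,a,b]$ with $a\in J$ and $2b<k$. Then $\#\mathcal S\ge n/200$. Define the \emph{colour} of a pair from $\mathcal S$ by
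\[
\psi\bigl([i,a,b],[i',a',b']\bigr)=\bigl(\{i,i'\},\ a+a',\ \{b,b'\}\bigr),
\]
where the braces denote multisets. The colour and one member of a pair determine the other member. Each colour belongs to at most $4m$ ordered pairs.

\begin{lemma}\label{le:colours}
A sum of fewer than $T$ products $xy$ with $x,y\in\mathcal S$ determines how many of these products have each colour.
\end{lemma}

\begin{proof}
Consider the coefficient of $X_iX_{i'}$. If $m\ge100$, apply \eqref{eq:product}. We have $|a-a'|<m/2<a+a'<m$, and $1,\omega_1,\dots,\omega_{m-1}$ are linearly independent over $\Q(\theta)$. So for each value of $a+a'$ we can read off the corresponding sum of products $\nu_b(\theta)\nu_{b'}(\theta)$. If $m<100$, this is trivial, as $s_1=1$. Since $b+b'<k$, we know this sum as a polynomial.

It remains to exclude a nontrivial relation $\sum_{b\le b'}c_{bb'}\nu_b\nu_{b'}=0$ with integers $|c_{bb'}|<T$. Let $b$ be the least first index that occurs, and put $x_0=T(b+1)$. Then $\nu_b(x_0)\ne0$, while $\nu_{b'}$ has a simple zero at $x_0$ for $b'>b$. Evaluating at $x_0$ gives $c_{bb}=0$. Differentiating then gives $\sum_{b'>b}c_{bb'}\nu_{b'}'(x_0)=0$. For $b'>b$, the number $\nu'_{b'+1}(x_0)$ is a nonzero multiple of $T\nu'_{b'}(x_0)$. So the first nonzero $c_{bb'}$ is divisible by $T$, a contradiction.
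\end{proof}

\subsection{Counting forms}
To tell our forms apart, we use the standard decoding rule for superimposed codes \cite{KS}.

\begin{proof}[Proof of Proposition \ref{pr:lower}]
The set $\mathcal S$ is indexed by a product of three intervals of integers. Let the longest of them have $q$ elements. Let $\mathcal A$ and $\mathcal B$ be the parts of $\mathcal S$ where this coordinate takes its first, respectively last, $\lfloor q/4\rfloor$ values. They have the same size $n_0\ge n/1000$. A colour determines the sum of the two values of this coordinate. So the colours of $\mathcal A\times\mathcal B$ differ from those of $\mathcal A\times\mathcal A$ and $\mathcal B\times\mathcal B$.

Put
\[
\ell=\lceil\log_2n\rceil,\qquad N=\Bigl\lfloor\frac{n_0^2}{400m\ell^3}\Bigr\rfloor,\qquad R=N(\ell^2+\ell+1).
\]
For large $n$ we have $N\gg n^2/(m\ell^3)$, $R\le n^2$ and $N(\ell+\ell^2)^2<T$. For $t=1,\dots,N$, choose $x_{t1},\dots,x_{t\ell}\in\mathcal A$ and $y_{t1},\dots,y_{t\ell^2}\in\mathcal B$ uniformly and independently. Set
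\[
v_t=\sum_jx_{tj}+\sum_ly_{tl},\qquad Q=\sum_tv_t^2 .
\]
Let $\mathcal C_t$ be the set of the at most $\ell^3$ colours $\psi(x_{tj},y_{tl})$, and let $\mathcal C=\bigcup_t\mathcal C_t$. By Lemma \ref{le:colours}, $Q$ determines $\mathcal C$. Every $y_{tl}$ belongs to
\[
\mathcal K_t=\{y\in\mathcal B:\psi(x_{tj},y)\in\mathcal C\text{ for all }j\}.
\]

We claim that the mean of $\#\mathcal K_t$ is at most $3\ell^3$. At most $\ell^4$ pairs $(j,y)$ satisfy $\psi(x_{tj},y)\in\mathcal C_t$. So at most $2\ell^3$ elements $y$ satisfy this for at least half of the indices $j$. Every other $y\in\mathcal K_t$ has
\begin{equation}\label{eq:false}
\psi(x_{tj},y)\in\bigcup_{t'\ne t}\mathcal C_{t'}\quad\text{for at least half of the indices }j .
\end{equation}

Fix $y\in\mathcal B$, and put $Z=\sum_{t'\ne t}\#(\mathcal C_{t'}\cap\psi(\mathcal A,y))$. The summands are independent, lie in $[0,\ell^3]$, and have mean at most $4m\ell^3/n_0$. So $Z$ has mean at most $n_0/100$. By Chernoff's bound, $Z\ge n_0/16$ has probability at most $2^{-n_0/(16\ell^3)}\le1/n$. Now condition on all choices with $t'\ne t$, and suppose that $Z<n_0/16$. Then \eqref{eq:false} has probability at most $2^\ell16^{-\ell/2}\le1/n$. The mean of $\#\mathcal K_t$ is therefore at most $2\ell^3+2$, which proves the claim.

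The number $|v_t|_2^2-\ell-\ell^2$ counts ordered pairs of repeated choices, so its mean is at most $2\ell^4/n_0\le\frac14$. By Markov's inequality, with probability at least $\frac14$ we have
\begin{equation}\label{eq:good}
\sum_t\#\mathcal K_t\le6N\ell^3\qquad\text{and}\qquad\sum_t|v_t|_2^2\le R .
\end{equation}
Fix the $x_{tj}$ so that \eqref{eq:good} holds for at least a quarter of the choices of the $y_{tl}$. Now $Q$ determines all the sets $\mathcal K_t$. Hence at most $\prod_t(\#\mathcal K_t)^{\ell^2}\le(6\ell^3)^{N\ell^2}$ of these choices give the same $Q$. We obtain at least $\frac14\bigl(n_0/(6\ell^3)\bigr)^{N\ell^2}$ different forms.

Each of them is a sum of $g=g_\O(r)$ squares. By Lemma \ref{le:norm}, the absolute values of the $gn$ integer coordinates of such a representation add up to at most $R$. Therefore
\[
\frac14\Bigl(\frac{n_0}{6\ell^3}\Bigr)^{N\ell^2}\le\binom{2gn+R}{R}\le\Bigl(\mathrm e\Bigl(1+\frac{2gn}R\Bigr)\Bigr)^R .
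\]
Take $R$-th roots, and use $N\ell^2/R\ge1-2/\ell$ and $n_0\le2^\ell$. This gives $1+2gn/R\gg n/\ell^3$. For large $n$ we conclude that
\[
g\gg\frac R{\ell^3}\gg\frac{n^2}{m\ell^4}=\frac{r^2mk^2}{\ell^4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:cyclotomic}]
The upper bound is Theorem \ref{th:main} with $\Delta=p^{d-1}$. The lower bound for $g_{\O_K}(r)$ is Proposition \ref{pr:lower} with $k=1$. For $g_\Z(rd)$, apply the proposition in rank $rd$ with $m=k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
By Minkowski's discriminant bound, an order of discriminant at most $X$ has degree $O(\log X)$. So the upper bound follows from Theorem \ref{th:relative} with $F=K$ and with $F=\Q$.

By \eqref{eq:disc}, there is an absolute constant $C_1$ such that our orders satisfy $\log\Delta\le C_1mk^2\LL$ whenever $mk\le d$. Put
\[
Y=\min\Bigl\{d^2,\frac{\log X}{C_1\LL}\Bigr\}.
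\]
It suffices to find an admissible order with $g_\O(r)\gg r^2Y\LL^{-4}$. If $Y<1$, take $m=k=1$, that is, $\O=\Z$.

Otherwise put $k=\max\{1,\lfloor Y/d\rfloor\}$ and $m_0=\min\{d/k,Y/k^2\}$. Then $m_0\ge1$ and $m_0k^2\ge Y/2$. Bertrand's postulate gives an odd prime $p=2m+1$ with $m_0/4\le m\le m_0$. The corresponding order has degree at most $d$ and discriminant at most $X$, and $mk^2\ge Y/8$. Proposition \ref{pr:lower} completes the proof.
\end{proof}

\end{document}
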